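\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\sog}{\mathfrak{so}}\newcommand{\pg}{\mathfrak p}
\newcommand{\hg}{\mathfrak h}\newcommand{\lgo}{\mathfrak l}
\newcommand{\aca}{\mathcal A}\newcommand{\xca}{\mathcal X}
\newcommand{\mca}{\mathcal M}\newcommand{\dca}{\mathcal D}
\newcommand{\ee}{\varepsilon}\newcommand{\unm}{\tfrac12}
\newcommand{\ricci}{\operatorname{Rc}}\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\sym}{\operatorname{sym}}
\newcommand{\kil}{\operatorname{B}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
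\newtheorem{remark}[theorem]{Remark}

\title[Non-K\"ahler compact Ricci solitons]{Non-K\"ahler Ricci solitons on orthogonal groups and real Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ever since Koiso and Cao found the first compact Ricci solitons which are not Einstein, it has been asked whether all such solitons come from K\"ahler geometry. We show that they do not. The groups $\Spin(N)$ and the real Grassmannians of large rank carry non-Einstein shrinking Ricci solitons with generic holonomy and positive Ricci curvature. We obtain them from the standard metric, whose Casimir spectrum has two eigenvalues barely above the stability threshold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

The fixed points of the Ricci flow on a compact manifold $M^d$, up to scaling and diffeomorphisms, are called {\it Ricci solitons}. Einstein metrics are the obvious examples. Any other one is gradient and shrinking (see \cite{Pe,C2}), that is,
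\begin{equation}\label{sol}
\ricci(g)+\Hess_g f=\rho g
\end{equation}
for a constant $\rho>0$ and a non-constant function $f$.

Such solutions are hard to find. There are none for $d\leq 3$ (see \cite{Ha,Iv}), and the earlier examples we are aware of are, up to finite quotients, the following:
\begin{enumerate}[{\small $\bullet$}]
\item K\"ahler--Ricci solitons on Fano manifolds, including
\begin{enumerate}[$\circ$]
\item those of cohomogeneity one \cite{K2,C1,DW},
\item those on toric manifolds and homogeneous toric bundles \cite{WZh,PS1};
\end{enumerate}
\item products of these with Einstein manifolds.
\end{enumerate}
In all of them the universal cover has $b_2>0$. Whether there is a compact non-Einstein soliton of any other kind is a basic question in the subject (see \cite{C2,DHW}). The numerical search of Dancer, Hall and Wang \cite{DHW} on several cohomogeneity one manifolds did not find one.

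A natural place to look is near an Einstein metric with $\ricci(g)=\rho g$. The linearization of \eqref{sol} there has essential solutions only if $2\rho$ is an eigenvalue, either of the Laplacian on functions or of the Lichnerowicz Laplacian $\Delta_L$ on transverse traceless (TT) tensors (see \cite{CHI,PS2,Kr} and the survey \cite{SS}). This happens on $\CC P^n$, but the resulting deformations are obstructed (see \cite{Kr,LZ}). We use instead spaces on which both spectra narrowly miss $2\rho$.

Our main result reads as follows. We denote by $g_{\kil}$ the standard metric, i.e., the one defined by the Killing form.

\begin{theorem}\label{main}
There are constants $k_0$ and $C$ with the following property. Let $M^d$ be $\Spin(N)$, $\SO(N)$ or a real Grassmannian (oriented or not), with rank $k\geq k_0$ as a symmetric space, and let $\ricci(g_{\kil})=\rho g_{\kil}$. Then $M$ admits a non-Einstein solution $(g,f)$ of \eqref{sol} such that:
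\begin{enumerate}[{\rm (i)}]
\item $g$ has cohomogeneity one and $(1-\frac Ck)g_{\kil}\leq g\leq(1+\frac Ck)g_{\kil}$.
\item The smallest and largest eigenvalues of $\frac1\rho\ricci(g)$ over $M$ are within $\frac Ck$ of $1-\sigma$ and $1+\sigma$, where $\sigma=\frac{\sqrt2}{2}$ for the Grassmannians and $\sigma=\frac{\sqrt3}{2}$ for the groups. In particular, $\ricci(g)>0$.
\item The restricted holonomy group of $g$ is $\SO(d)$.
\end{enumerate}
The Grassmannian of $k$-planes in $\RR^N$ with $N>2k$ admits two non-homothetic such solitons.
\end{theorem}

\begin{corollary}
There are infinitely many compact simply connected non-Einstein Ricci solitons which are neither K\"ahler nor Riemannian products. Infinitely many of them are $2$-connected and odd-dimensional.
\end{corollary}

The starting point of the proof is the method used by E.~Lauret and J.~Lauret in \cite{LL} to decide the stability of standard Einstein metrics. One expresses $\Delta_L$ through Casimir operators, compares their eigenvalues with $2\rho$, and computes the rest from structural constants. For symmetric spaces the first two steps go back to Koiso \cite{K1} and, for Perelman's entropy, to Cao and He \cite{CH}. Stability depends only on the sign of the differences with $2\rho$, whereas we exploit their size.

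If $g_{\kil}$ is scaled so that $\rho$ is of order $N$, then our spaces have an eigenfunction and a TT-eigentensor whose eigenvalues $2\rho+\delta_\Delta$ and $2\rho+\delta_L$ exceed $2\rho$ by amounts independent of $N$ (see Table \ref{data}). To leading order in $\frac1k$, equation \eqref{sol} reduces to two equations for the normalized amplitudes $\beta$ and $Z$ of these two modes:
\begin{equation}\label{reduced}
\beta(\delta_\Delta-4Z)=0,\qquad \delta_LZ-2Z^2=4c\beta^2,
\end{equation}
where $c=1$ for the Grassmannians and $c=2$ for the groups. Thus the tensor mode lowers the Laplace eigenvalue to $2\rho$, and the potential in turn sustains the tensor mode. There is a real solution with $\beta\neq0$ because the Casimir eigenvalues satisfy
$$
0<\delta_\Delta<2\delta_L .
$$
Expanding in the inverse of the dimension is a familiar formal device in general relativity (see \cite{EST}). We make it rigorous here by Newton's method in a weighted $\ell^1$ algebra of power series, a standard setting in validated numerics, although no computer is needed.

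We have not computed $k_0$, and the argument says nothing about low dimensions such as $d=4$. For new inhomogeneous {\it Einstein} metrics on symmetric spaces, we refer to the recent paper \cite{CR}.

After recalling some curvature formulas in \S\ref{preli}, we compute in \S\ref{standard} the structural constants and the two Casimir eigenvalues. In \S\ref{eq-sec}, we write \eqref{sol} as a system of three ordinary differential equations with no boundary conditions. This system is solved in \S\ref{exist-sec}, and the proof of Theorem \ref{main} is completed in \S\ref{hol-sec}.

\section{Preliminaries}\label{preli}

Let $L/H$ be a homogeneous space of a compact semisimple Lie group, and let $Q$ be an inner product on $\lgo$ with $-\kil_\lgo=2bQ$. Consider a $Q$-orthogonal $H$-invariant decomposition
$$
\lgo=\hg\oplus\pg_0\oplus\pg_1\oplus\pg_2,\qquad d_i:=\dim\pg_i,
$$
with $[\pg_i,\pg_i]\subset\hg$ for all $i$. The only structural constant is then
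$$
[012]=\sum Q([X^0_\alpha,X^1_\beta],X^2_\gamma)^2,
$$
where $\{X^i_\alpha\}$ is an orthonormal basis of $\pg_i$. We set $a_i:=[012]/d_i$ and $Q_i:=Q|_{\pg_i}$. The mean Ricci eigenvalue of the metric $\sum x_iQ_i$ on $\pg_i$ is (see \cite{WZ} or \cite[Section 2]{BF})
\begin{equation}\label{rhoi}
\rho_i=\frac{b}{x_i}+\frac{a_i}{2}\,\frac{x_i^2-x_j^2-x_l^2}{x_0x_1x_2},\qquad\{i,j,l\}=\{0,1,2\}.
\end{equation}

Now let $g=dr^2+\sum x_i(r)Q_i$ and $f=f(r)$, denote $\frac{d}{dr}$ by a dot, and put
$$
\xi:=\unm\sum d_i\frac{\dot x_i}{x_i}-\dot f .
$$
Assume that $\ricci(g)$ is block diagonal on $\RR\partial_r\oplus\pg_0\oplus\pg_1\oplus\pg_2$, with scalar blocks. Then the eigenvalues of $\ricci(g)+\Hess_gf$ on $\pg_i$ and on $\partial_r$ are respectively (see \cite{DW,DHW})
\begin{equation}\label{Ri}
R_i=\rho_i-\unm\left(\tfrac{d^2}{dr^2}+\xi\tfrac{d}{dr}\right)\log x_i,\qquad
R_r=-\dot\xi-\tfrac14\sum d_i\Big(\frac{\dot x_i}{x_i}\Big)^2 .
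\end{equation}

\section{The standard metrics}\label{standard}

Both families are described by two integers $p,q\geq5$ and a number $c\in\{1,2\}$. We use the norm $|X|^2=-\unm\tr X^2$ on $\sog(N)=\Lambda^2\RR^N$ and fix orthonormal vectors $e_0,e_1\in\RR^N$. The subgroup $\SO(N-1)$ is the stabilizer of $e_0$.

\subsection{Grassmannians}
Let $\RR^N=\RR e_0\oplus\RR e_1\oplus\RR^p\oplus\RR^q$, and let $M$ be the Grassmannian of oriented $(p+1)$-planes, with the metric $g_0$ induced by $|\cdot|^2$. Let $s:M\to[0,1]$ be the squared length of the projection of $e_0$ onto the plane. Its level sets are the orbits of $L=\SO(N-1)$, and
$$
\gamma(t)=\RR^p\oplus\RR(\cos t\,e_1+\sin t\,e_0),\qquad 0\leq t\leq\tfrac\pi2,
$$
is a normal geodesic with principal isotropy $H=\SO(p)\times\SO(q)$. We take $Q=|\cdot|^2$ and
$$
\pg_0=\RR^p\wedge\RR^q,\qquad\pg_1=e_1\wedge\RR^p,\qquad\pg_2=e_1\wedge\RR^q .
$$
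Thus $b=p+q-1$ and $[012]=pq$. The $H$-modules $\RR\gamma'$, $\pg_0$, $\pg_1$, $\pg_2$ are irreducible and pairwise inequivalent.

\subsection{Orthogonal groups}
Let $\RR^N=\RR e_0\oplus\RR e_1\oplus\RR^p$, put $q:=p$, and let $M=\SO(N)$ with $g_0=\frac14|\cdot|^2$. The level sets of $s(a):=\unm(1-\langle ae_0,e_0\rangle)$ are the orbits of $L=\SO(N-1)\times\SO(N-1)$, acting on both sides. The rotation $\gamma(t)$ of angle $2t$ in the plane of $e_0,e_1$ is a normal geodesic, with $H=\Delta\SO(p)$. We let $Q$ be the inner product with squared norm $\unm(|X|^2+|Y|^2)$ at $(X,Y)\in\lgo$, and
\begin{gather*}
\pg_0=\{(X,-X):X\in\sog(p)\},\\
\pg_1=\{(X,X):X\in e_1\wedge\RR^p\},\qquad
\pg_2=\{(X,-X):X\in e_1\wedge\RR^p\}.
\end{gather*}
Thus $b=2(p-1)$ and $[012]=p(p-1)$. Here $\pg_1$ and $\pg_2$ are equivalent. However, if $E$ is the reflection with $Ee_0=-e_0$, then the isometry $a\mapsto Ea^{-1}E$ preserves $s$, fixes $\gamma$ pointwise and swaps the factors of $L$. It therefore acts as $1$ on $\pg_1$ and as $-1$ on $\pg_2$.

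\begin{table}[ht]
$$
\begin{array}{c|c|c|c|c|c|c|c}
M&c&d_1,d_2&d_0&[012]&\rho&\delta_\Delta&\delta_L\\[1mm]\hline\hline\rule{0pt}{14pt}
\Gr_{p+1}(\RR^{p+q+2})&1&p,\,q&pq&pq&p+q&4&4\\[1mm]\hline\rule{0pt}{14pt}
\SO(p+2)&2&p,\,p&\frac{p(p-1)}2&p(p-1)&2p&4&8\\[1mm]\hline\hline
\end{array}
$$
\caption{Structural constants and Casimir gaps of $g_0$.}\label{data}
\end{table}

\subsection{Common features}\label{common}
In both cases $g_0$ is a multiple of $g_{\kil}$, with Einstein constant
$$
\rho=p+q .
$$
We keep this normalization from now on. We have $d=1+\rho+d_0$ and
\begin{equation}\label{const}
b=\rho-c,\qquad a_0=c,\qquad a_1=q+1-c,\qquad a_2=p+1-c .
\end{equation}
Evaluating the action fields along $\gamma$ gives $s(\gamma(t))=\sin^2t$ and
\begin{equation}\label{g0}
g_0=dt^2+Q_0+s\,Q_1+(1-s)Q_2 .
\end{equation}
Moreover, any symmetric $2$-tensor which is invariant under all the isometries of $g_0$ preserving $s$ is block diagonal along $\gamma$, with scalar blocks.

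\subsection{Casimir eigenvalues}
The following computation explains the choice of these spaces. On a symmetric space, both the Laplacian and $\Delta_L$ are given by the Casimir operator of the transitive group (see \cite{K1}). Relative to the Killing form, the Casimir eigenvalues of $\sog(N)$ on $\RR^N$ and on $\sym_0(\RR^N)$ are $\frac{N-1}{2(N-2)}$ and $\frac N{N-2}$. The second one is the number $\lambda_\tau$ of \cite{LL}.
\begin{enumerate}[{\small $\bullet$}]
\item On $\SO(N)$, the matrix coefficients of $\RR^N$ are eigenfunctions, and $\sym_0(\RR^N)\subset\sym(\sog(N))$ gives left-invariant TT-eigentensors. Their eigenvalues for the Killing metric of the group, whose Einstein constant is $\frac14$, are $\frac{N-1}{2(N-2)}$ and $\unm\lambda_\tau$. For $g_0$ they are $2\rho+4$ and $2\rho+8$.
\item On the Grassmannian, by Frobenius reciprocity, $\sym_0(\RR^N)$ occurs once in functions, once in $1$-forms and three times in symmetric $2$-tensors, hence once in TT-tensors. Its eigenvalue for $g_0$ is $2\rho\lambda_\tau=2\rho+4$.
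\end{enumerate}
These are the gaps in Table \ref{data}. They will come out of the equations again in Lemma \ref{expand}.

\section{The soliton equation}\label{eq-sec}

We use $s$ as a coordinate, denote $\frac d{ds}$ by a prime and consider the polynomials
$$
\theta:=s(1-s),\qquad J:=2p-2\rho s,\qquad A:=(q+1)s+(p+1)(1-s).
$$
They satisfy
\begin{equation}\label{ident}
\begin{gathered}
\theta'^2=1-4\theta,\qquad J=\rho\theta'+p-q,\qquad (J+2\theta')\theta'-2A=-4(\rho+2)\theta,\\
2\theta\Big(\frac ps-\frac q{1-s}\Big)=J,\qquad
2\theta\Big(\frac p{s^2}+\frac q{(1-s)^2}\Big)=\frac{J\theta'}{\theta}+2\rho .
\end{gathered}
\end{equation}
The unknowns are three smooth functions $y,z,\omega$ on $[0,1]$ such that
$$
\tau:=1-\theta z>0,\qquad W:=1+\theta\omega>0 .
$$
They define on the union of the principal orbits the metric
\begin{equation}\label{g}
g=e^y\Big(\frac{dt^2}{W}+Q_0+\frac s\tau\,Q_1+\frac{1-s}\tau\,Q_2\Big).
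\end{equation}

\begin{lemma}\label{smooth}
The metric $g$ extends to a smooth metric on $M$, which is invariant under every isometry of $g_0$ preserving $s$.
\end{lemma}

\begin{proof}
By \eqref{g0}, the operator $T:=\unm\Hess_{g_0}s$ has eigenvalues $\theta',\,0,\,1-s,\,-s$ on $\partial_t,\pg_0,\pg_1,\pg_2$. Hence $T^2-\theta'T$ has eigenvalues $0,0,\theta,\theta$. Since $ds^2=4\theta\,dt^2$,
$$
g=e^y\Big(g_0-\frac{\omega}{4W}\,ds\otimes ds+\frac z\tau\,g_0\big((T^2-\theta'T)\cdot,\cdot\big)\Big).
$$
The right hand side is smooth on $M$ and has the stated invariance. Its eigenvalues relative to $g_0$ are $e^y/W$, $e^y$ and $e^y/\tau$, so it is positive definite.
\end{proof}

We need the following auxiliary functions, all smooth on $[0,1]$:
\begin{equation}\label{aux}
\begin{aligned}
\kappa&:=-\frac{\tau'}{\tau}=\theta'z+\theta\kappa_1,&\qquad \kappa_1&:=\frac{z'+\theta'z^2}{\tau},\\
\mu&:=\frac{W'}{W}=\theta'\omega+\theta\mu_1,& \mu_1&:=\frac{\omega'-\theta'\omega^2}{W},\\
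\eta&:=2(c\theta'-J)z+\theta\big((p-q)z^2-2\omega'\big),& \zeta&:=\frac{1-\tau^2}{\theta}=2z-\theta z^2,\\
v&:=2(c\theta'-J)z+4\theta'\omega+(p-q)\theta z^2,& U&:=4\theta W,\\
V&:=J+2\theta'+\theta v .
\end{aligned}
\end{equation}
The potential is the function of $s$ defined, up to a constant, by
\begin{equation}\label{f}
f'=\unm\big((d-2)y'+\rho\kappa\big)+\frac{J\omega-\eta}{4W}.
\end{equation}
It is therefore a smooth function on $M$.

\begin{proposition}\label{ode}
The pair $(g,f)$ satisfies \eqref{sol} if $F_0=F_1=F_2=0$ on $[0,1]$, where
\begin{align*}
F_0:={}&Uy''+Vy'+2\rho(e^y-1)+c\zeta,\\
F_1:={}&4W\kappa'+(J+2\theta')\kappa_1+v\kappa-4\omega-(8+4c)z+Az^2,\\
F_2:={}&2\eta'+\theta'\big((p-q)z^2-2\omega'\big)-8cz+cz^2+J(2\kappa_1+2\omega\kappa-\mu_1)-\eta\mu\\
&+2\rho\omega+2(J\omega-\eta)y'+2W\big(\rho(y'+\kappa)^2+(d_0-1)y'^2\big).
\end{align*}
\end{proposition}

\begin{proof}
By continuity it suffices to work on $0<s<1$, where \eqref{Ri} applies by Lemma \ref{smooth} and \S\ref{common}. We have $x_0=e^y$, $x_1=e^ys/\tau$, $x_2=e^y(1-s)/\tau$, so
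\begin{equation}\label{logs}
(\log x_0)'=y',\quad(\log x_1)'=y'+\kappa+\tfrac1s,\quad(\log x_2)'=y'+\kappa-\tfrac1{1-s}.
\end{equation}
The arc length $r$ is determined by $\dot s^2=e^{-y}U$. Put $I:=J+\theta\eta$. From \eqref{ident}, \eqref{f} and \eqref{logs},
\begin{equation}\label{P}
P:=e^y\xi\dot s=U\Big(\unm\sum d_i(\log x_i)'-f'\Big)=\unm Uy'+WJ-\theta(J\omega-\eta)=I+\unm Uy'.
\end{equation}
Since $e^y\ddot s=\unm(U'-Uy')$ and $I+\unm U'=V$, we get for any function $u(s)$ that
$$
e^y(\ddot u+\xi\dot u)=\mca u:=Uu''+Vu'.
$$
On the other hand, \eqref{rhoi} and \eqref{const} give
$$
2e^y\rho_0=2\rho-c\zeta,\qquad
2e^y\rho_1=\frac{2b\tau-2a_1}{s}+a_1\zeta,\qquad
2e^y\rho_2=\frac{2b\tau-2a_2}{1-s}+a_2\zeta .
$$
We must prove that the four functions $S_r:=2e^y(\rho-R_r)$ and
$$
S_i:=2e^y(\rho-R_i)=\mca\log x_i-2e^y\rho_i+2\rho e^y,\qquad i=0,1,2,
$$
vanish. This follows from the identities
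\begin{equation}\label{S}
S_0=F_0,\qquad S_1=S_2,\qquad sS_1+(1-s)S_2-S_0=\theta F_1,\qquad S_r-S_0=\theta F_2,
\end{equation}
the first of which is clear.

For the second one, $\theta\,\mca\log\frac s{1-s}=V-4W\theta'$, so
$$
\theta(S_1-S_2)=V-\big[(4W+2b\tau)\theta'-2a_1(1-s)+2a_2s+(q-p)\theta\zeta\big].
$$
By \eqref{const}, the bracket equals $J+2\theta'+\theta\big((4\omega-2bz)\theta'+(q-p)\zeta\big)$. This is $V$, because $-b\theta'+q-p=c\theta'-J$.

For the third one, we use $s\,\mca\log s+(1-s)\mca\log(1-s)=-4W$ to obtain
\begin{align*}
sS_1+(1-s)S_2-S_0&=U\kappa'+V\kappa-4W-4b\tau+2(a_1+a_2)+2\rho-A\zeta\\
&=U\kappa'+V\kappa-4\theta\omega+4b\theta z-2Az+\theta Az^2 .
\end{align*}
Here $V\kappa=(J+2\theta')\theta'z+\theta\big((J+2\theta')\kappa_1+v\kappa\big)$, and so the result is $\theta F_1$ by \eqref{ident}.

Finally, $\xi=Pe^{-y/2}U^{-1/2}$ by \eqref{P}, and hence
$$
S_r=2P'-P\Big(y'+\frac{U'}U\Big)+2\theta W\sum d_i\big((\log x_i)'\big)^2+2\rho e^y .
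$$
Put $\Sigma:=2W\big(\rho(y'+\kappa)^2+(d_0-1)y'^2\big)$. Using \eqref{ident} and \eqref{logs}, and then $I=J+\theta\eta$ and $J'=-2\rho$, we obtain
\begin{align*}
S_r-S_0={}&2I'-I\Big(\frac{\theta'}\theta+\mu+2y'\Big)+W\Big(\frac{J\theta'}{\theta}+2\rho+2J(y'+\kappa)\Big)+2\rho-c\zeta+\theta\Sigma\\
={}&\big[\theta'\eta+2WJ\kappa-c\zeta\big]+\big[J\theta'\omega-I\mu\big]+\theta\big(2\eta'+2\rho\omega+2(J\omega-\eta)y'+\Sigma\big).
\end{align*}
By \eqref{aux} and $\theta'^2=1-4\theta$, the two brackets are respectively
$$
\theta\Big(\theta'\big((p-q)z^2-2\omega'\big)-8cz+cz^2+2J(\kappa_1+\omega\kappa)\Big),\qquad-\theta(J\mu_1+\eta\mu).
$$
This proves the last identity in \eqref{S}.
\end{proof}

\section{Solutions in large rank}\label{exist-sec}

We expand around the zero of $J$, where the volume of $M$ concentrates. Set
$$
x:=s-\frac p\rho,\qquad\ee:=\frac1p+\frac1q .
$$
Then $J=-2\rho x$ and $\theta=\theta_0+\theta_1x-x^2$, where $\theta_0=pq/\rho^2\leq\frac14$ and $|\theta_1|\leq1$. Note that
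\begin{equation}\label{eps}
\rho\,\theta_0\,\ee=1,\qquad\frac1\rho\leq\frac\ee4,\qquad\frac{d_0\,\ee}{\rho}=\frac{d_0}{pq}=\frac1c+O(\ee).
\end{equation}
From now on $\ee$ is small, and all bounds, including those implied by $O(\cdot)$, are independent of $p$ and $q$. No assumption is made on the ratio $p/q$.

\subsection{The linear operator}
Let $\aca$ and $\xca$ be the Banach spaces of complex power series $u=\sum_{n\geq0}u_nx^n$ with respective norms
$$
\|u\|_\aca=\sum|u_n|4^n,\qquad\|u\|_\xca=\sum\Big(1+n+\frac{n^2}\rho\Big)|u_n|4^n .
$$
The space $\aca$ is a Banach algebra. Its elements are holomorphic on the disc $|x|<4$, and the interval $0\leq s\leq1$ lies in $|x|\leq1$. The norms in $\aca$ of $x$, $\theta$ and $\theta'$ are bounded, and
\begin{equation}\label{der}
\|u\|_\aca,\ \|u'\|_\aca,\ \tfrac1\rho\|u''\|_\aca\ \leq\ \|u\|_\xca .
\end{equation}
Thus
$$
D:\xca\longrightarrow\aca,\qquad Du:=xu'-\tfrac2\rho\,\theta u'',
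$$
is uniformly bounded. Note that $D1=0$ and $Dx=x$. We denote by $\pi_n$ the projection which deletes the coefficient of $x^n$.

\begin{lemma}\label{linear}
The operators
$$
\pi_1(D-1):\pi_1\xca\to\pi_1\aca,\qquad\pi_0D:\pi_0\xca\to\pi_0\aca,\qquad D+1:\xca\to\aca
$$
are invertible, and their inverses have norm at most $6$.
\end{lemma}

\begin{remark}
The Laplacian of $g_0$ on functions of $s$ is $2\rho D-2\theta'\frac d{ds}$. It is triangular on the monomials, and its diagonal entries $2n(\rho+2n)$ are Casimir eigenvalues. The weights are chosen so that this diagonal dominates.
\end{remark}

\begin{proof}
We have
$$
Dx^n=\Big(n+\tfrac{2n(n-1)}\rho\Big)x^n-\tfrac{2n(n-1)}\rho\big(\theta_1x^{n-1}+\theta_0x^{n-2}\big).
$$
Write each of the three operators as $\Lambda+\Lambda'$, with $\Lambda$ its diagonal part. The entries of $\Lambda$ are $n+e+\frac{2n(n-1)}\rho$, where $e=-1,0,1$ respectively and $n\neq-e$. Their absolute values are at least $\frac13(1+n+\frac{n^2}\rho)$, so $\|\Lambda^{-1}\|\leq3$. Moreover,
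$$
\|\Lambda'x^n\|_\aca\leq\tfrac{2n(n-1)}\rho\big(\tfrac14+\tfrac1{64}\big)4^n\leq\unm\|\Lambda x^n\|_\aca .
$$
As the norm is of $\ell^1$ type, $\|\Lambda'\Lambda^{-1}\|\leq\unm$, and a Neumann series gives the result.
\end{proof}

\subsection{Expansion of the equations}
We write
$$
(y,z,\omega)=\ee\,(Y,Z,\Omega),
$$
and denote by $Y_n,Z_n,\Omega_n$ the coefficients of $x^n$. Lemma \ref{linear} leaves out the linear coefficient of $F_0$ and the constant coefficient of $F_1$. These correspond to the two Casimir eigenvalues near $2\rho$ and need a finer normalization, so we set
$$
E_0:=\tfrac1\ee\,(F_0'-y'F_0)\big|_{x=0},\qquad E_1:=\tfrac1\ee\,F_1\big|_{x=0}.
$$

\begin{lemma}\label{expand}
On any ball of fixed radius about $0$ in $\xca^3$, and for $\ee$ small, $F_0,F_1,F_2$ are holomorphic maps of $(Y,Z,\Omega)$ with values in $\aca$. Uniformly on the ball,
\begin{align}
-\tfrac1{2\rho\ee}F_0&=(D-1)Y+O(\ee),\label{e0}\\
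-\tfrac1{2\rho\ee}F_1&=DZ+O(\ee),\label{e1}\\
\tfrac1{2\rho\ee}F_2&=(D+1)\Omega+4Z+2xZ'+\tfrac1cY'^2+O(\ee)\label{e2}
\end{align}
in the norm of $\aca$, and
\begin{align}
E_0&=4(Z_0-1)Y_1+12\theta_1Y_2+24\theta_0Y_3+2cZ_1+O(\ee),\label{E0}\\
E_1&=2Z_0^2-(16+4c)Z_0-4\Omega_0+10\theta_1Z_1+8\theta_0Z_2+O(\ee).\label{E1}
\end{align}
\end{lemma}

\begin{proof}
We first work in $\aca$. By \eqref{der}, the functions $y,z,\omega$ and their first derivatives are $O(\ee)$, and their second derivatives are $O(\rho\ee)$. In particular, $\tau$ and $W$ are invertible, with inverses $1+O(\ee)$, and holomorphy follows. The coefficients $J$, $A$, $p-q$ are $O(\rho)$, and any term which is $O(\ee)$ is also $O(\rho\ee^2)$ by \eqref{eps}. From \eqref{aux},
\begin{gather*}
\kappa,\ \mu=O(\ee),\qquad\kappa_1=z'+O(\ee^2),\qquad\mu_1=\omega'+O(\ee^2),\qquad v,\ \eta=O(\rho\ee),\\
\kappa'=\frac{(\theta z)''}\tau+\kappa^2=\theta z''+O(\rho\ee^2),\qquad
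\eta'=4\rho z-2Jz'-2\theta\omega''+O(\rho\ee^2).
\end{gather*}
Therefore, up to errors $O(\rho\ee^2)$,
\begin{gather*}
F_0=4\theta y''+Jy'+2\rho y,\qquad F_1=4\theta z''+Jz',\\
F_2=-4\theta\omega''-J\omega'+2\rho\omega+8\rho z-2Jz'+2d_0y'^2 .
\end{gather*}
Together with \eqref{eps}, this gives \eqref{e0}--\eqref{e2}.

In the rest of the proof, everything is evaluated at $x=0$. There, all derivatives of $y,z,\omega$ of order at most three are $O(\ee)$. The point is that each large coefficient now either vanishes or comes with a factor $\theta_0$:
$$
J=0,\qquad A=1+\tfrac2\ee,\qquad|p-q|\,\theta_0\leq\rho\,\theta_0=\tfrac1\ee .
$$
Thus $v=O(\ee)$ and $v'=4\rho z+O(\rho\ee^2)$, so that $\theta_0v'=4Z_0+O(\ee)$. Up to errors $O(\ee)$ we then have
$$
U=4\theta_0,\qquad U'=4\theta_1,\qquad V=2\theta_1,\qquad V'+2\rho=4Z_0-4 .
$$
Formula \eqref{E0} follows by substituting these into the exact identity
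$$
F_0'-y'F_0=(V'+2\rho)y'+(U'+V)y''+Uy'''+c\zeta'-y'(Uy''+Vy'+c\zeta).
$$
Similarly, $\kappa'=-2z+2\theta_1z'+\theta_0z''+O(\ee^2)$ and $v\kappa=O(\ee^2)$, whence
$$
F_1=4\theta_0z''+10\theta_1z'-(16+4c)z-4\omega+\tfrac2\ee z^2+O(\ee^2),
$$
which is \eqref{E1}.
\end{proof}

If the errors are dropped, then \eqref{e0}--\eqref{e2} vanish for $Y=c\beta x$, $Z$ constant and $\Omega=-4Z-c\beta^2$. The two remaining equations become $\beta(4-4Z)=0$ and $4cZ-2Z^2=4c\beta^2$. These are the equations \eqref{reduced}, with the gaps $\delta_\Delta=4$ and $\delta_L=4c$ of Table \ref{data}. Their solutions with $\beta\neq0$ are
\begin{equation}\label{beta}
Z=1,\qquad\beta=\pm\sigma,\qquad\sigma:=\sqrt{1-\tfrac1{2c}}\,.
\end{equation}

\subsection{Existence}

\begin{proposition}\label{exist}
Let $\beta=\pm\sigma$. For all $p,q$ with $\ee$ sufficiently small, the system $F_0=F_1=F_2=0$ has a solution with real coefficients such that
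$$
(Y,Z,\Omega)=u_*+O(\ee)\quad\text{in }\xca^3,\qquad u_*:=(c\beta x,\ 1,\ -4-c\beta^2).
$$
\end{proposition}

\begin{proof}
Consider the map from the unit ball about $u_*$ in $\xca^3$ to $\pi_1\aca\times\pi_0\aca\times\aca\times\CC^2$ given by
$$
\Phi:=\Big(-\frac{\pi_1F_0}{2\rho\ee},\ -\frac{\pi_0F_1}{2\rho\ee},\ \frac{F_2}{2\rho\ee},\ E_0,\ E_1\Big).
$$
At a zero of $\Phi$, clearly $F_1=F_2=0$. Also $F_0$ is a multiple of $x$, and it vanishes because $E_0=0$. It is therefore enough to find a real zero of $\Phi$.

By Lemma \ref{expand}, $\Phi=\Phi_0+\Psi$, where $\Phi_0$ is obtained by dropping the errors. The map $\Phi_0$ is polynomial of degree two, with uniformly bounded coefficients, and $\Phi_0(u_*)=0$. The map $\Psi$ is holomorphic and $O(\ee)$, so by the Cauchy estimates $d\Psi=O(\ee)$ on the ball of radius $\unm$.

We claim that $\Theta:=d\Phi_0(u_*)$ has a uniformly bounded inverse. Consider the equation $\Theta(\hat Y,\hat Z,\hat\Omega)=w$, and call a quantity {\it known} if it is a uniformly bounded linear function of $w$. Since $(D-1)x=0$ and $D1=0$, the first two components involve only $\pi_1\hat Y$ and $\pi_0\hat Z$. By Lemma \ref{linear}, these are uniquely determined and known. The third component is
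$$
(D+1)\hat\Omega+4\hat Z+2x\hat Z'+2\beta\hat Y',
$$
so by Lemma \ref{linear} again, the third equation amounts to $\hat\Omega=-4\hat Z_0-2\beta\hat Y_1+\text{known}$. The last two equations then read
$$
4c\beta\,\hat Z_0=\text{known},\qquad(4-4c)\hat Z_0+8\beta\,\hat Y_1=\text{known}.
$$
As $|\beta|\geq\frac{\sqrt2}{2}$, they have a unique solution, which is known. This proves the claim.

Now $\Gamma(u):=u-\Theta^{-1}\Phi(u_*+u)$ satisfies
$$
\|\Gamma(0)\|\leq C_1\ee,\qquad\|d\Gamma(u)\|\leq C_1(\ee+\|u\|)\quad\text{for }\|u\|\leq\unm,
$$
with $C_1$ independent of $p$ and $q$. For small $\ee$, it is therefore a contraction of the closed ball of radius $2C_1\ee$. It preserves the series with real coefficients, so its fixed point is real.
\end{proof}

\section{Ricci curvature and holonomy}\label{hol-sec}

We now complete the proof of Theorem \ref{main}. The rank is $k=\min\{p,q\}+1$ for the Grassmannians and $k=\lfloor N/2\rfloor$ for the groups, so $\ee=O(\frac1k)$.

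For large $k$, Proposition \ref{exist} provides real analytic functions $y,z,\omega$ on $[0,1]$ of size $O(\ee)$. Thus $\tau,W>0$, and by Lemma \ref{smooth} and Proposition \ref{ode}, the pair $(g,f)$ is a smooth solution of \eqref{sol}. It lifts from $\SO(N)$ to $\Spin(N)$. It also descends to the non-oriented Grassmannian, since reversing the orientation of planes is an isometry of $g_0$ which preserves $s$.

\subsection{The potential}
By \eqref{f}, \eqref{eps} and the estimates in the proof of Lemma \ref{expand}, we have in $\aca$ that
\begin{equation}\label{fprime}
f'=\unm(d-2)\,\ee\,Y'+O(\rho\ee)=\rho\Big(\frac\beta2+O(\ee)\Big).
\end{equation}
Hence $f$ is not constant. On a compact manifold this forces $\Hess_gf\neq0$, and $g$ is not Einstein.

By \eqref{sol}, the potential is determined by $g$ up to a constant, so it is invariant under all isometries of $g$. Thus $g$ has cohomogeneity exactly one, and the rest of part (i) follows from \eqref{g0} and \eqref{g}.

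The minimum set of $f$ is the orbit $s=0$, of codimension $p+1$, if $\beta>0$. It is the orbit $s=1$, of codimension $q+1$, if $\beta<0$. The two solitons are therefore not homothetic when $p\neq q$, which is the last assertion of the theorem.

\subsection{Ricci curvature}
The eigenvalues of $\Hess_gf$ are
$$
e^{-y}\big(Uf''+\unm(U'-Uy')f'\big)\ \text{ on }\partial_t,\qquad\unm e^{-y}U(\log x_i)'f'\ \text{ on }\pg_i .
$$
By \eqref{fprime} and the Cauchy estimates, $f''=O(\rho\ee)$ on $[0,1]$. Using \eqref{logs}, we find that the eigenvalues of $\frac1\rho\ricci(g)$ on $\partial_t,\pg_0,\pg_1,\pg_2$ are, up to $O(\ee)$,
$$
1-\beta(1-2s),\qquad1,\qquad1-\beta(1-s),\qquad1+\beta s .
$$
Together with \eqref{beta}, this gives part (ii).

\subsection{Holonomy}
We pass to the universal cover and replace $L$ by a connected cover acting on it. At each of the points $\gamma(0)$ and $\gamma(\frac\pi2)$, the normal and tangent spaces to the singular orbit are irreducible and inequivalent modules of the isotropy algebra. At $\gamma(0)$ they are $\RR^{p+1}$ and $\RR^{p+1}\otimes\RR^q$ for the Grassmannians, and $\RR^{p+1}$ and $\sog(p+1)$ for the groups. At $\gamma(\frac\pi2)$ the same holds with $p$ and $q$ interchanged.

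The distributions tangent to the de Rham factors of $g$ are $L$-invariant. One of them, say $\dca$, must then contain the normal space at $\gamma(0)$. Up to reparametrization $\gamma$ is a $g$-geodesic, so it stays in the leaf of $\dca$ through $\gamma(0)$. This leaf is preserved by the isotropy group of $\gamma(0)$, whose Lie algebra contains $\pg_1$. It follows that at $\gamma(\frac\pi2)$ the space $\dca$ contains both the normal vector $\gamma'(\frac\pi2)$ and the values of the action fields of $\pg_1$. The latter are tangent to the orbit and are nonzero by \eqref{g0}. Hence $\dca$ is the whole tangent bundle, and $g$ is irreducible.

By Berger's classification (see \cite[Chapter 10]{Be}), a compact simply connected irreducible manifold which is not Einstein either has holonomy $\SO(d)$ or is K\"ahler. The second case is impossible: $\Spin(N)$ and the oriented Grassmannians of rank at least three have finite $\pi_2$, and so $b_2=0$. This proves part (iii) and concludes the proof of Theorem \ref{main}. \qed

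\end{document}
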